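\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Had}{\mathsf{Had}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hI}{\widehat{I}}

\begin{document}
\title{How to Store Any Correlated Source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A server holds $n$ correlated files. It would like to keep them in space close to their joint entropy, and to retrieve any one of them by reading little more than the entropy of that file. Viola, Weinstein and Yu solved this \emph{locally-decodable source coding} problem for the steps of a random walk on a fixed graph. They observed that it has no solution for most distributions when each file is one symbol, and asked which distributions admit one.

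We show that once the files are long, \emph{every} stationary source does in the cell-probe model, and we determine the exact worst-case price. Whenever
\[ 1/\alpha+1/\beta\le 1, \]
the files can be stored in $\alpha$ times their joint entropy so that each is retrieved, without error, by reading $\beta$ times its own entropy, up to lower-order terms. For example, $\alpha=\beta=2$ works regardless of the number of files and of how they depend on each other. Conversely, every pair with $1/\alpha+1/\beta>1$ is impossible for an explicit source, even with nonlinear encoding and adaptive probes.

The upper bound comes from a data structure with point-wise guarantees. It is within a factor $1+\eps$ of the optimal curve for quasi-polynomially many records. In particular, \emph{every} static problem with Boolean queries can be solved with linear space and $O(1)$ bit probes per instance, when the same query is put to sufficiently many instances.
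\end{abstract}

\section{Introduction}

Suppose that a database receives $n$ files $X_1,\ldots,X_n$, each a sequence of $N$ symbols. They may be the readings of $n$ sensors, $n$ aligned genomes, or the columns of a table. Write $HN$ for their joint entropy and $H_iN$ for the entropy of $X_i$. The interesting case is
\begin{equation}\label{eq:corr}
H_i\;\ll\; H\;\ll\;\sum_{i}H_i ,
\end{equation}
where the collection is highly compressible and each file is a small part of it. The database must answer requests for individual files. There are two obvious designs. Compressing everything together gives the optimal space $HN$, but a request may have to read all of it. Compressing each file alone gives the optimal reading cost $H_iN$, but wastes all the correlation. One would like both costs to be within a constant factor of optimal.

This is the problem of \emph{locally-decodable source coding} (LDSC) for correlated files, as posed by Viola, Weinstein and Yu~\cite{VWY20}. They give an essentially optimal solution when the files are the successive vertices of a random walk on a fixed regular graph, and extend it to other graphs. They also point out a general obstacle: every static data structure problem is an LDSC problem, whose files are the answers to its queries. Hence, for most distributions on one-symbol files, either the space or the decoding time is nearly trivial. For explicit distributions with limited independence, linear space forces $\Omega(\lg n)$ probes. This leads them to ask which distributions have an efficient scheme whose space is proportional to the entropy.

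In these hard instances a file fits in one memory word. In the storage applications behind the question, a file occupies a great many words. We therefore ask:
\begin{quote}
Which kinds of correlation among \emph{long} files are compatible with both near-optimal space and near-optimal retrieval, and what is the best tradeoff between the two?
\end{quote}
We answer this for the standard model of correlated sources, in which the sequence of records $(X_{1,j},\ldots,X_{n,j})$, $j=1,2,\ldots$, is stationary. The dependence inside a record is arbitrary. For instance, the records may be independent samples from any of the hard distributions above. We measure retrieval by the number of bits in the memory cells probed, and write $\lg$ for $\log_2$.

\subsection{Main Results}

To see what is at stake, let $f:\{0,1\}^h\to\{0,1\}^n$ be a random function with $n=h^{10}$. Let the records be $f(y_1),\ldots,f(y_N)$ for independent uniform $y_j$. Then $H\approx h$ and $H_i\approx1$. Storing the $y_j$ makes a request read $h$ bits per symbol, and storing the files takes $h^9$ times the optimal space. Since $f$ has no structure and the records are independent, one might expect that little else can be done. In fact, about $2h$ bits of storage and $2$ bits of reading per record suffice.

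\begin{theorem}[Every source is locally decodable, Informal]\label{thm:upper}
Let $\alpha,\beta>0$ satisfy $1/\alpha+1/\beta\le1$. Every stationary source over finite alphabets can be stored in $(\alpha H+o(1))N$ expected bits, so that each file $X_i$ is retrieved with no error by reading $(\beta H_i+o(1))N$ expected bits.
\end{theorem}

Thus redundancy $H/t$ buys a reading overhead of $1+t$, for any $t>0$. The theorem covers, for example, any $n$ functions of the state of a stationary random walk on a finite graph. It also covers richer requests. A subset of the files, or a function applied to each record, can be declared an additional file without changing $H$. So one representation of size about $2HN$ allows \emph{every} subset and \emph{every} per-record statistic to be read at twice its own entropy.

Our second result is that this curve is exact. Let $\Had_h$ be the source in which each record is an independent uniform codeword of the Hadamard code of dimension $h$.

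\begin{theorem}[Matching lower bound, Informal]\label{thm:lower}
If $1/\alpha+1/\beta>1$, then the conclusion of Theorem~\ref{thm:upper} fails for $\Had_h$, for all large enough constants $h$. This holds for arbitrary encoders and adaptive decoders, and for every word size that grows with $N$, such as $w=\Theta(\lg N)$.
\end{theorem}

The simplest proof of Theorem~\ref{thm:upper} needs files of length exponential in $n$. Our data structure works for much shorter files, and needs no distribution at all. Suppose that records and file symbols are written in arbitrary prefix-free codes of length at most $B$. For a given input, let $S$ be the total length of the records and $L_i$ the total length of file $i$.

\begin{theorem}[Point-wise bounds for shorter files]\label{thm:short}
Fix $\eps\in(0,1]$ and $\alpha,\beta>0$ with $1/\alpha+1/\beta=1$. There is a constant $C$ for which the following guarantees are achievable on every input, for all $n\ge2$ and word sizes $w\le\sqrt N$.
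\begin{enumerate}
\item If $N\ge 2^{C\lg^5(nB)}$, the space is at most $(1+\eps)\alpha S$ bits and file $i$ is retrieved by reading at most $(1+\eps)\beta L_i$ bits.
\item If $N\ge (nB)^{C}$, the space is at most $(1+3(nB)^{-\eps/2})S$ bits and file $i$ is retrieved by reading at most $4(nB)^{\eps}L_i$ bits.
\end{enumerate}
\end{theorem}

Through the correspondence between LDSC and static problems, the first item gives the following.

\begin{corollary}[Mass production of data structures]\label{cor:mass}
For every $\eps>0$ there is a constant $C$ with the following property. Take any static problem with $h$-bit databases and $n\ge\max(h,2)$ Boolean queries, and any $N\ge2^{C\lg^5n}$. Then $N$ databases can be stored in $(2+\eps)hN$ bits, so that any one query is answered on all of them with $(2+\eps)N$ bit probes.
\end{corollary}

In particular, no super-constant lower bound for linear space survives this kind of amortization. This includes both of the LDSC lower bounds in~\cite{VWY20}.

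\begin{remark}
The results concern whole files, and this is necessary: for most sources, retrieving a single symbol remains hard even when the files are long (Proposition~\ref{prop:symbol}). Also, we count memory accesses. A query computes all $n$ symbols of each record that it reads, so its running time can be much larger than its number of probes. We do not obtain the word-RAM bounds that \cite{VWY20} also ask for.
\end{remark}

\subsection{Technical Overview}

We store every record in compressed form, using about $HN$ bits. A query for $X_i$ can afford to read a fraction $p=tH_i/H$ of the records in full. This reveals only a $p$-fraction of $X_i$, but it also reveals a $p$-fraction of \emph{every other file}. The query can use this knowledge as a receiver in coded caching uses its cache~\cite{MN14}. We store XORs of pieces of many different files, arranged so that each query can cancel every piece but its own. Each query uses a $p$-fraction of the XORs, and each bit of them that it reads gives it one bit of its file. So the XORs occupy $H_iN/p=HN/t$ bits, however many files there are.

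To arrange the cancellations, we give each record a label in $\{0,1\}^d$ and each file $i$ a set $A_i$ of coordinates. Query $i$ reads the records whose labels have low Hamming weight on $A_i$. The rest of file $i$ is moved onto those labels by changing only coordinates in $A_i$, and all pieces that land on one label are XORed. If the sets $A_i$ are disjoint, the moves of other files do not affect the weight on $A_i$. Query $i$ has then read the origin of every foreign piece that it meets. Disjointness forces $d\ge n$, so we use sets with small intersections. A foreign move now changes the weight slightly, and the query compensates by reading a slightly larger Hamming ball. This brings $d$ down to polylogarithmic or logarithmic. Queries with different entropies simply use balls of different radii.

For the lower bound, we first condition on which queries probe which cells. This costs a constant number of bits per cell, which is negligible when words are long, and it removes adaptivity. Next, the files in a low-dimensional subspace of the Hadamard code can be recovered from any basis of the subspace. Different bases lead to mostly different cells, so the cells must be redundant.

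The difficulty is that cells differ in popularity. A few popular cells might carry all the redundancy and serve every query. We order the cells by popularity and apply the argument to each tail of the order, conditioned on the more popular cells. This gives one inequality per threshold. A suitable combination of them is a tangent line to the curve $1/\alpha+1/\beta=1$.

\subsection{Related work}

Most work on LDSC concerns access to single symbols of one sequence. For independent symbols and for dictionaries, the redundancy was reduced by P\u{a}tra\c{s}cu~\cite{Pat08} and Dodis, P\u{a}tra\c{s}cu and Thorup~\cite{DPT10}, and after~\cite{VWY20} by Yu~\cite{Yu20} and Hu et al.~\cite{HLYZZ25}. The information-theoretic line of work~\cite{MHMP15,MCW15,TBW18,CTV26} includes sources with memory. Applied to our sequence of records, these schemes retrieve a file by decoding every record.

The tradeoff between storage and retrieval for correlated sources was formulated by Nayak, Ramaswamy and Rose~\cite{NRR05,RNR10} under the name \emph{fusion coding}, generalizing the Gray--Wyner network~\cite{GW74}. Grouping stored bits by the set of queries that read them, as we do in Section~\ref{sec:lower}, is their framework. Dupraz et al.~\cite{DMRK16} study retrieval when earlier requests serve as side information. Ramkumar, Raviv and Tamo~\cite{RRT23} study access versus redundancy for quantized linear queries. We know of no earlier result that bounds both overheads by constants independent of the source.

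The cancellation mechanism is not ours. It is that of coded caching, due to Maddah-Ali and Niesen~\cite{MN14}. Its use for arbitrary functions of redundantly held data is due to Li, Maddah-Ali, Yu and Avestimehr~\cite{LMYA18}, and a related trick appears in Pudl\'ak, R\"odl and Sgall~\cite{PRS97}. Our warmup is essentially a grid-indexed caching scheme~\cite{YCTC17,TR18}, with the cache filled at query time and the broadcast written into memory. Tolerating small perturbations of the labels is an idea from the Ruzsa--Szemer\'edi graphs of Alon, Moitra and Sudakov~\cite{AMS12}, which Shanmugam, Tulino and Dimakis~\cite{STD17} applied to caching. We implement it with Nisan--Wigderson designs~\cite{NW94}.

On the lower bound side, deducing redundancy from many recovery sets goes back to Katz and Trevisan~\cite{KT00}. G\'al and Miltersen~\cite{GM07} proved a product tradeoff between redundancy and time for storing a codeword. Their argument uses that different inputs differ on many queries. It forces a query to touch a set of cells, but not to read a large part of it, as is needed for long files.

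\section{Preliminaries}

\subsection{Sources and the cell-probe model}

A \emph{source} is a stationary process $(X_{1,j},\ldots,X_{n,j})_{j\ge1}$ over finite alphabets. We write $H$ for its entropy rate and $H_i$ for the entropy rate of its $i$th coordinate. File $i$ is $X_i=(X_{i,1},\ldots,X_{i,N})$. We use the chain rule, Fano's inequality, and the following standard facts~\cite{CT06}. The entropy of $m$ consecutive terms of a stationary process, divided by $m$, tends to its entropy rate. Every prefix-free code for a finite random variable $Y$ has expected length at least $H(Y)$, and some such code with nonempty codewords has expected length at most $H(Y)+1$.

A data structure maps its input deterministically to an array of $w$-bit cells. A query probes cells adaptively, and its cost in bits is $w$ times the number of probes. The length of the array may depend on the input. In the lower bound, the query is told this length for free.

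\subsection{Space Benchmarks}

For sources, fix any word size $w=w(N)$ with $w\to\infty$ and $w\le N^{1/3}$.

\begin{definition}
A pair $(\alpha,\beta)$ of positive reals is \emph{achievable} for a source if the following holds for every $\eps>0$ and all large $N$. There is a data structure with expected space at most $(\alpha H+\eps)N$ bits, in which query $i$ always returns $X_i$ and reads at most $(\beta H_i+\eps)N$ bits in expectation.
\end{definition}

Theorems~\ref{thm:upper} and~\ref{thm:lower} say that \emph{$(\alpha,\beta)$ is achievable for all sources if and only if $1/\alpha+1/\beta\le1$.} The point-wise benchmarks are defined as follows.

\begin{definition}
An \emph{$(n,N,B)$-table problem} consists of finite sets $\Omega_1,\ldots,\Omega_N$ and maps $f_{ij}:\Omega_j\to\{0,1\}^*$ for $0\le i\le n$ and $j\in[N]$. The image of each map is a prefix-free set of strings with lengths in $[1,B]$, and each $f_{0j}$ is injective. The input is a list of \emph{records} $y_j\in\Omega_j$. Query $i\in[n]$ must return $(f_{ij}(y_j))_{j\in[N]}$. We set
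\[ L_i=\sum_{j=1}^N|f_{ij}(y_j)| \quad (0\le i\le n),\qquad S=L_0 . \]
\end{definition}

Thus $f_{0j}$ encodes the $j$th record, and $f_{ij}$ encodes its contribution to file $i$. The maps are known to all algorithms. Note that $N\le L_i\le BN$ for every $i$.

\subsection{Designs and Hamming balls}

Let $a,J\ge1$ be integers, and put
\begin{equation}\label{eq:kd}
k=100aJ^2,\qquad d=600J^2k .
\end{equation}
The first lemma is the standard greedy construction of a design~\cite{NW94}.

\begin{lemma}\label{lem:design}
If $n\le2^a$, there are sets $A_1,\ldots,A_n\subseteq[d]$ of size $k$ with $|A_i\cap A_{i'}|\le a$ for all $i\ne i'$.
\end{lemma}
\begin{proof}
Split $[d]$ into $k$ groups of size $600J^2$. We use only sets that have one element in each group. A uniformly random such set meets a fixed one in at least $a$ elements with probability at most $\binom ka(600J^2)^{-a}\le(e/6)^a\le2^{-a}$. By the union bound, any family of fewer than $2^a$ sets can be extended.
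\end{proof}

For $T\subseteq\{0,1\}^k$, let $T^+$ be the set of points within Hamming distance $a$ of $T$. The \emph{density} of $T$ is $|T|/2^k$.

\begin{lemma}\label{lem:ball}
For every $\theta\in[2^{-a},1]$ there is a set $T\subseteq\{0,1\}^k$ of density at least $\theta$ such that $T^+$ has density at most $e^{4a/J}\theta$.
\end{lemma}
\begin{proof}
Let $b(x)=2^{-k}\binom kx$ and $V(x)=\sum_{y\le x}b(y)$. Let $r$ be the least integer with $V(r)\ge\theta$, and let $T$ consist of the strings of weight at most $r$. Hoeffding's inequality gives $V(k/2-\Delta)\le e^{-2\Delta^2/k}$ for $\Delta\ge0$. Since $V(r)\ge2^{-a}$, we get $r\ge k/2-\sqrt{ka}=k/2-10aJ$.

Every integer $y$ with $r-J\le y<k$ thus satisfies $y\ge k/2-11aJ>0$, and
\[
\frac{b(y)}{b(y+1)}=\frac{y+1}{k-y}\ge\frac{k/2-11aJ}{k/2+11aJ}\ge1-\frac{44aJ}{k}\ge1-\frac1{2J}.
\]
It follows that $b(x-j)\ge b(x)/2$ for all $x\ge r$ and $1\le j\le J$. Hence $V(x-1)\ge Jb(x)/2$, that is, $V(x)\le(1+2/J)V(x-1)$ for all $x\ge r$. The density of $T^+$ is therefore
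\[ V(r+a)\le(1+2/J)^{a+1}V(r-1)\le e^{4a/J}\theta. \qedhere \]
\end{proof}

\section{Data Structures for Arbitrarily Correlated Files}

\subsection{Warmup: Records on a Grid}

Suppose that records have $h$ bits, and that file $i$ is obtained by applying an arbitrary function $f_i:\{0,1\}^h\to\{0,1\}$ to each record.

\begin{proposition}
Let $q\ge2$ and $N=q^n$. The records can be stored in $N(h+q-1)$ bits, so that each file is retrieved by reading a $1/q$ fraction of these bits.
\end{proposition}
\begin{proof}
Index the records by $v\in\mathbb{Z}_q^n$, and let $\mathbf{e}_i$ be the $i$th unit vector. For each $v$, store the record $y_v$ and the $(q-1)$-bit string
\[
P_v=\bigoplus_{i:\,v_i=0}\big(f_i(y_{v+\mathbf{e}_i}),\,f_i(y_{v+2\mathbf{e}_i}),\,\ldots,\,f_i(y_{v+(q-1)\mathbf{e}_i})\big).
\]
Query $i$ reads $y_v$ and $P_v$ for all $v$ in the hyperplane $v_i=0$. For such a $v$, the term of any $i'\ne i$ involves only records in the same hyperplane, so the query can cancel it. What remains is the value of $f_i$ on the other $q-1$ points of the line through $v$ in direction $\mathbf{e}_i$. These lines cover the grid.
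\end{proof}

For $q=h$, the space is below $2hN$ bits and a query reads fewer than $2N$ bits. We next allow variable lengths and files of different sizes, and we reduce the number of records needed.

\subsection{General Tables}

\begin{theorem}\label{thm:table}
There is an absolute constant $C_0$ with the following property. Let $t>0$ and $\delta\in(0,1]$, and let $a,J\ge1$ be integers with $2^a\ge\max(n,B/t)$. Suppose that
\[ N\ge (C_0nB/\delta)^2\cdot2^{C_0aJ^4}\qquad\text{and}\qquad w\le\sqrt N. \]
Then every $(n,N,B)$-table problem has a data structure that, on every input, occupies at most $(1+\delta)(1+1/t)S$ bits and answers query $i$ by reading at most $(1+\delta)(1+te^{4a/J})L_i$ bits.
\end{theorem}

\begin{proof}
Define $k,d$ by \eqref{eq:kd}, and take $A_1,\ldots,A_n$ from Lemma~\ref{lem:design}. Put $D=2^d$ and $\gamma=\delta/3$. For $C_0$ large enough, the hypothesis gives
\begin{equation}\label{eq:large}
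\sqrt N\ge C_0\,nBD/\delta .
\end{equation}

\paragraph{Labels and packets.} We assign each position $j\in[N]$ a \emph{label} in $\{0,1\}^d$ by applying an $\F_2$-affine map to the binary expansion of $j-1$. For a label $u$ and $0\le i\le n$, the \emph{packet} $W_{i,u}$ is the concatenation of the strings $f_{ij}(y_j)$ over the positions $j$ with label $u$, in increasing order of $j$.

Fix the input. Under a random affine map the labels are uniform and pairwise independent. So $|W_{i,u}|$ has mean $L_i/D$ and variance at most $BL_i/D$. By Chebyshev's inequality,
\[
\Pr\big[\,|W_{i,u}|>(1+\gamma)L_i/D\,\big]\le\frac{BD}{\gamma^2L_i}\le\frac{BD}{\gamma^2N}.
\]
There are $(n+1)D$ packets, so by \eqref{eq:large} some affine map satisfies $|W_{i,u}|\le(1+\gamma)L_i/D$ for all of them. The encoder uses the first such map. It pads each packet $W_{i,u}$ with zeros to exactly $\ell_i=\lceil(1+\gamma)L_i/(Dw)\rceil$ cells. Since $Dw\le D\sqrt N\le\gamma N$, we have
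\begin{equation}\label{eq:packets}
D\ell_iw\le(1+2\gamma)L_i\qquad(0\le i\le n).
\end{equation}

A \emph{header} holds the affine map and the numbers $L_0,\ldots,L_n$ in fields of fixed width. It takes $O(d\lg N+n\lg(BN)+w)$ bits, which is at most $\gamma N$ by \eqref{eq:large}. Given the header, a packet can be parsed into its strings, because the codes are prefix-free. In particular, $W_{0,u}$ determines the records with label $u$, and hence determines $W_{i,u}$ for every $i$.

\paragraph{Folding the files.} For $i\in[n]$, let $\theta_i=\min(1,tL_i/S)$. Then $\theta_i\ge\min(1,t/B)\ge2^{-a}$. Let $T_i$ be the set that Lemma~\ref{lem:ball} gives for $\theta_i$, and let $p_i\ge\theta_i$ be its density. These sets are determined by the header. Call a label $v$ \emph{$i$-special} if $v|_{A_i}\in T_i$. There are $p_iD$ such labels.

Distribute the points of $\{0,1\}^k\setminus T_i$ among the points of $T_i$ in round-robin order. Each point of $T_i$ receives at most $\lceil1/p_i-1\rceil\le1/p_i$ of them. For a label $u$ that is not $i$-special, let $\pi_i(u)$ be obtained by replacing $u|_{A_i}$ with the point of $T_i$ that received it. Thus $\pi_i(u)$ is $i$-special and agrees with $u$ outside $A_i$.

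For an $i$-special label $v$, let the \emph{message} $M_{i,v}$ be the concatenation of the padded packets $W_{i,u}$ over $u\in\pi_i^{-1}(v)$, in lexicographic order. It has at most $m_i$ cells, where $m_i=\lfloor\ell_i/p_i\rfloor$ if $p_i<1$ and $m_i=0$ if $p_i=1$. For every label $v$, define the \emph{parity}
\[
P_v=\bigoplus_{i:\ v\text{ is $i$-special}}M_{i,v},
\]
where all messages are padded on the right with zeros to $\max_im_i$ cells.

\paragraph{Data structure construction and space analysis.} The memory consists of the header, the $D$ packets $W_{0,u}$, and the $D$ parities $P_v$. All addresses can be computed from the header. If $p_i<1$, then $\theta_i<1$, so $p_i\ge tL_i/S$. By \eqref{eq:packets},
\[ Dm_iw\le(1+2\gamma)L_i/p_i\le(1+2\gamma)S/t . \]
The total number of bits is therefore at most
\[ \gamma N+(1+2\gamma)S+(1+2\gamma)S/t\le(1+\delta)(1+1/t)S. \]

\paragraph{Query algorithm.} Query $i$ reads
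\begin{enumerate}
\item the header;
\item the packet $W_{0,u}$, for every $u$ with $u|_{A_i}\in T_i^+$;
\item the first $m_i$ cells of $P_v$, for every $i$-special $v$.
\end{enumerate}
The second item determines $W_{i,u}$ for all $i$-special $u$.

Now let $v$ be $i$-special, and consider a term $M_{i',v}$ of $P_v$ with $i'\ne i$. Every $u\in\pi_{i'}^{-1}(v)$ agrees with $v$ outside $A_{i'}$. So $u|_{A_i}$ and $v|_{A_i}$ differ in at most $|A_i\cap A_{i'}|\le a$ places, and $u|_{A_i}\in T_i^+$. The query has thus read $W_{0,u}$ for all these $u$, and it can compute $M_{i',v}$. Cancelling these terms from the first $m_i$ cells of $P_v$ leaves $M_{i,v}$. Every label that is not $i$-special lies in $\pi_i^{-1}(v)$ for some $i$-special $v$. Hence the query learns all the packets $W_{i,u}$, and parses them to obtain its answer.

The header costs at most $\gamma L_i$ bits. By Lemma~\ref{lem:ball} and \eqref{eq:packets}, the second item costs at most
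\[ e^{4a/J}\theta_i\cdot D\ell_0w\le(1+2\gamma)\,te^{4a/J}L_i \]
bits. The third costs $p_iDm_iw\le D\ell_iw\le(1+2\gamma)L_i$ bits. Adding the three bounds proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
For the first item, take $t=\beta-1$, so that $1+1/t=\alpha$. Take $\delta=\eps/4$, $a=\lceil\lg\max(n,B/t)\rceil$ and $J=\lceil4a/\delta\rceil$. Then $(1+\delta)e^{4a/J}\le e^{\eps/2}\le1+\eps$ and $aJ^4=O(\lg^5(nB))$.

For the second item, take $t=1/\delta=(nB)^{\eps/2}$, $a=\lceil\lg(nB)\rceil\le2\lg(nB)$ and $J=\lceil24/\eps\rceil$. Then $(1+\delta)(1+1/t)\le1+3\delta$ and $e^{4a/J}\le(nB)^{12/J}\le(nB)^{\eps/2}$, while $aJ^4=O(\lg(nB))$.
\end{proof}

Corollary~\ref{cor:mass} is the first item with $\alpha=\beta=2$, $w=1$ and $B=h$. The records are the databases, and $f_{ij}$ is the answer to query $i$.

\subsection{Matching the entropy of a stationary source}

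\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume that $1/\alpha+1/\beta=1$. Fix $\delta\in(0,1]$ and a block length $m$. Cut the $N$ positions into $\lceil N/m\rceil$ blocks of length at most $m$, and treat each block as one record of a table problem. Let $\Omega_j$ be the support of block $j$. Let $f_{0j}$ be a prefix-free code for the block, and $f_{ij}$ a prefix-free code for the part of $X_i$ in it. Choose each code to have expected length within one bit of the entropy.

By stationarity all full blocks can use the same codes, so $B$ is bounded independently of $N$. If $m$ is a large enough constant, then for all large $N$,
\[ \E[S]\le(H+\delta)N,\qquad \E[L_i]\le(H_i+\delta)N\quad(i\in[n]). \]
For large $N$ the first item of Theorem~\ref{thm:short} applies, with $\delta$ in place of $\eps$. (If $n=1$, duplicate the file.) Its bounds hold on every input, so we may take expectations. The expected space is at most $(1+\delta)\alpha(H+\delta)N$, and query $i$ reads at most $(1+\delta)\beta(H_i+\delta)N$ expected bits. Since $\delta$ was arbitrary, $(\alpha,\beta)$ is achievable.
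\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{The Tradeoff is Optimal}

In the source $\Had_h$, the data $Z=(Z_1,\ldots,Z_N)$ consists of independent uniform vectors in $\F_2^h$. For each nonzero $u\in\F_2^h$ there is a file $X_u=(\langle u,Z_j\rangle)_{j\in[N]}$. The joint entropy rate is $h$, and every file has rate $1$. For convenience we add the constant file $X_0$, whose query reads nothing.

\begin{theorem}\label{thm:tangent}
Fix $h\ge16$ and $\alpha,\beta>0$, and put $\eta=(\beta+\lceil4\lg h\rceil+2)/\sqrt h$. Suppose that along a sequence $N\to\infty$, with $w\to\infty$, there are data structures for $\Had_h$ with expected space at most $\alpha hN$ bits, in which each query reads at most $\beta N$ expected bits and errs with probability $o(1)$. Then for every $t>0$,
\[ t^2(\alpha-1)+\beta\;\ge\;(1+2t)(1-\eta). \]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
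Let $1/\alpha+1/\beta>1$. Choose $\alpha'>\max(\alpha,1)$ and $\beta'>\beta$ with $1/\alpha'+1/\beta'>1$. For $t=1/(\alpha'-1)$, the last condition reads $\beta'<1+t$. If $(\alpha,\beta)$ is achievable for $\Had_h$, then Theorem~\ref{thm:tangent} applies to $(\alpha',\beta')$ and gives $\beta'\ge1+t-(1+2t)\eta$. Since $\eta\to0$ as $h\to\infty$, this is false for large $h$.
\end{proof}

We now prove Theorem~\ref{thm:tangent}. Throughout, $o(1)$ refers to $N\to\infty$ with $h,\alpha,\beta,t$ fixed.

\paragraph{Removing adaptivity.} On a given input, the \emph{type} of a cell is the set of $u\in\F_2^h$ whose queries probe it. Let $\Pi$ be the list of the types of all cells, in address order. It has a prefix-free encoding with $2^h$ bits per cell (a continuation bit and $2^h-1$ membership bits) and one final stop bit. Hence
\[ H(\Pi)\le2^h\alpha hN/w+1=o(N). \]
We condition on $\Pi$ and normalize by $N$, writing
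\[ \hH(\cdot\mid\cdot)=H(\cdot\mid\cdot,\Pi)/N,\qquad \hI(\cdot\,;\cdot\mid\cdot)=I(\cdot\,;\cdot\mid\cdot,\Pi)/N . \]

List all possible types $\tau_1,\tau_2,\ldots$ in nonincreasing order of their \emph{popularity} $\rho_c=|\tau_c|/2^h$. Let $Y_c$ be the contents of the cells of type $\tau_c$, in address order, and let $\sigma_cN$ be the expected number of bits in $Y_c$. Since $\Pi$ determines the length of $Y_c$, we have $\hH(Y_c)\le\sigma_c$. The space bound, and the query bound averaged over $u$, give
\begin{equation}\label{eq:budget}
\sum_c\sigma_c\le\alpha h,\qquad\sum_c\rho_c\sigma_c\le\beta .
\end{equation}
Query $u$ can be simulated from $\Pi$ and the strings $Y_c$ with $u\in\tau_c$. By Fano's inequality,
\begin{equation}\label{eq:decode}
\hH\big(X_u\mid(Y_c)_{c:\,u\in\tau_c}\big)=o(1).
\end{equation}

We split each $\sigma_c$ into new information and redundancy:
\[ e_c=\hH(Y_c\mid Y_{<c}),\qquad r_c=\sigma_c-e_c\ge0 . \]
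The memory is a function of $Z$. Also $Z$ consists of $h$ of the files, and $\hH(Z)=h-o(1)$. Together with \eqref{eq:decode}, this yields
\begin{equation}\label{eq:total}
h-o(1)\le\sum_ce_c\le h .
\end{equation}
The main lemma says that each tail of the order needs redundancy in proportion to the information it carries.

\begin{lemma}\label{lem:tail}
For every index $c_0$,
\[ \frac1h\sum_{c\ge c_0}e_c\;\le\;\sum_{c\ge c_0}\rho_cr_c+\eta+o(1). \]
\end{lemma}

\begin{proof}
Let $\kappa=\lceil4\lg h\rceil\le h$. By \eqref{eq:budget}, the types with $\rho_c>1/\sqrt h$ have $\sum e_c\le\sum\sigma_c\le\beta\sqrt h$. Dropping them from the tail lowers the left side by at most $\beta/\sqrt h$, and does not raise the right side. So it suffices to assume $\rho_{c_0}\le1/\sqrt h$ and prove the inequality with $(\kappa+2)/\sqrt h$ in place of $\eta$.

For a matrix $U\in\F_2^{h\times\kappa}$, let $X_U=(X_{Uv})_{v\in\F_2^\kappa}$ and
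\[ F(U)=\hH(X_U\mid Y_{<c_0}). \]
For every basis $v_1,\ldots,v_\kappa$ of $\F_2^\kappa$, the files $X_{Uv_1},\ldots,X_{Uv_\kappa}$ determine $X_U$. We bound the average of $F$ over a uniformly random $U$ from both sides.

\emph{Lower bound on $\E F$.} Let $u_1,u_2,\ldots$ be independent uniform vectors in $\F_2^h$, and put
\[ g(j)=\E_{u_1,\ldots,u_j}\hH(X_{u_1},\ldots,X_{u_j}\mid Y_{<c_0}). \]
Then $g(0)=0$ and $g(\kappa)=\E F$. The increments of $g$ are nonincreasing, by symmetry and because conditioning reduces entropy.

Let $\Delta$ be the corank of the square matrix with columns $u_1,\ldots,u_h$. Then $\hH(Z\mid X_{u_1},\ldots,X_{u_h})\le\Delta$. Counting nonzero kernel vectors gives $\E\Delta\le\E[2^\Delta-1]=(2^h-1)/2^h<1$. Therefore $g(h)\ge\hH(Z\mid Y_{<c_0})-1\ge\sum_{c\ge c_0}e_c-1$. By concavity,
\begin{equation}\label{eq:Flow}
\frac{\E F}{\kappa}\ge\frac{g(h)}h\ge\frac1h\sum_{c\ge c_0}e_c-\frac1h .
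\end{equation}

\emph{Upper bound on $\E F$.} Let $\iota_c(U)=\hI(Y_c;X_U\mid Y_{<c})$. Then
\begin{equation}\label{eq:iota}
0\le\iota_c(U)\le e_c,\qquad\sum_c\iota_c(U)\le\hH(X_U)\le\kappa .
\end{equation}
Fix $U$ and a basis $v_1,\ldots,v_\kappa$. Let $R$ be the set of $c\ge c_0$ such that $\tau_c$ contains some $Uv_l$, and write $Y_R=(Y_c)_{c\in R}$. By \eqref{eq:decode}, we have $\hH(X_U\mid Y_{<c_0},Y_R)=o(1)$. Hence
\begin{align*}
F(U)&=\hH(Y_R\mid Y_{<c_0})-\hH(Y_R\mid Y_{<c_0},X_U)+o(1)\\
&\le\sum_{c\in R}\sigma_c-\sum_{c\in R}\hH(Y_c\mid Y_{<c},X_U)+o(1)\\
&=\sum_{c\in R}\big(r_c+\iota_c(U)\big)+o(1).
\end{align*}
The inequality uses subadditivity for the first term, and the chain rule with additional conditioning for the second.

The summands are nonnegative and do not depend on the basis. Choose the basis uniformly at random, so that each $v_l$ is a uniform nonzero vector. Then $\Pr[c\in R]\le\kappa\,\rho_c(U)$, where $\rho_c(U)$ is the fraction of nonzero $v\in\F_2^\kappa$ with $Uv\in\tau_c$. Thus
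\[ \frac{F(U)}\kappa\le\sum_{c\ge c_0}\rho_c(U)\big(r_c+\iota_c(U)\big)+o(1). \]

Now let $U$ be random. The $2^\kappa-1$ vectors $Uv$ are uniform and pairwise independent. So $\rho_c(U)$ has mean $\rho_c$ and variance at most $1/(4(2^\kappa-1))\le h^{-4}$, which gives $\E|\rho_c(U)-\rho_c|\le h^{-2}$. Using \eqref{eq:iota}, \eqref{eq:total} and $\rho_c\le1/\sqrt h$, we obtain
\begin{align*}
\frac{\E F}\kappa&\le\sum_{c\ge c_0}\rho_cr_c+\E\sum_{c\ge c_0}\rho_c\,\iota_c(U)+\sum_{c\ge c_0}e_c\E|\rho_c(U)-\rho_c|+o(1)\\
&\le\sum_{c\ge c_0}\rho_cr_c+\frac\kappa{\sqrt h}+\frac1h+o(1).
\end{align*}
Comparing this with \eqref{eq:Flow} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tangent}]
Put $\lambda_c=h\rho_c$. For each $x\in[0,\infty]$, the indices with $\lambda_c\le x$ form a tail of the order. So Lemma~\ref{lem:tail} gives
\begin{equation}\label{eq:threshold}
\sum_{c:\,\lambda_c\le x}(\lambda_cr_c-e_c)\ge-h\eta-o(1).
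\end{equation}
The error term is uniform in $x$, since the number of types does not depend on $N$. Define
\[ \psi(\lambda)=1+\max(0,2t-\lambda)=1+\int_0^{2t}\mathbf{1}[\lambda\le x]\,dx\qquad(\lambda\ge0). \]
Adding \eqref{eq:threshold} for $x=\infty$ to its integral over $x\in[0,2t]$, we get
\begin{equation}\label{eq:weighted}
\sum_c\psi(\lambda_c)\lambda_cr_c\ge\sum_c\psi(\lambda_c)e_c-(1+2t)h\eta-o(1).
\end{equation}
For all $\lambda\ge0$ we have $\psi(\lambda)+\lambda\ge1+2t$. We also have $\lambda\psi(\lambda)\le t^2+\lambda$, because $\lambda(2t-\lambda)\le t^2$.

By \eqref{eq:budget} and \eqref{eq:total}, $\sum_cr_c\le(\alpha-1)h+o(1)$ and $\sum_c\lambda_c(r_c+e_c)\le\beta h$. Therefore
\begin{align*}
h\big(t^2(\alpha-1)+\beta\big)+o(1)&\ge\sum_c(t^2+\lambda_c)r_c+\sum_c\lambda_ce_c\\
&\ge\sum_c\psi(\lambda_c)\lambda_cr_c+\sum_c\lambda_ce_c\\
&\ge\sum_c\big(\psi(\lambda_c)+\lambda_c\big)e_c-(1+2t)h\eta-o(1)&&\text{by \eqref{eq:weighted}}\\
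&\ge(1+2t)(1-\eta)h-o(1)&&\text{by \eqref{eq:total}.}
\end{align*}
Dividing by $h$ and letting $N\to\infty$ completes the proof.
\end{proof}

\subsection{Single symbols remain hard}

Finally, we check that Theorem~\ref{thm:short} cannot be extended to single symbols or to very short files. The proof is Miltersen's counting argument~\cite{Mil93}, applied to $N$ records at a time.

\begin{proposition}\label{prop:symbol}
Let $h$ be large and $2\le n\le2^{h/4}$, and let $N\le2^{h/4}$ be a power of two. The following holds for all but a $2^{-n2^h/4}$ fraction of the functions $f:\{0,1\}^h\to\{0,1\}^n$. Every data structure that stores arbitrary $y_1,\ldots,y_N\in\{0,1\}^h$ in $\lfloor nN/2\rfloor$ bits, and returns the bit $f(y_j)_i$ on query $(i,j)$, reads more than $h/2$ bits in the worst case.
\end{proposition}
\begin{proof}
Suppose that $f$ has such a data structure which reads at most $h/2$ bits. Split $\{0,1\}^h$ into $2^h/N$ fixed lists of $N$ records. Then $f$ is determined by the memory contents for these lists and by the $nN$ decision trees of the queries. The memory contents take at most $n2^h/2$ bits. Each tree takes at most $h2^{h/2}$ bits, so all the trees take at most $nh2^{3h/4}\le n2^h/4$ bits. Hence there are at most $2^{3n2^h/4}$ such functions, out of $2^{n2^h}$.
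\end{proof}

In particular, when $2\alpha h\le n\le2^{h/4}$, worst-case space $\alpha hN$ and reading cost $\beta N$ require $N=\Omega(h/\beta)$ for most $f$. For $n$ polynomial in $h$, the file length needed for constant overheads therefore lies between polynomial and quasi-polynomial.

\begin{thebibliography}{HLYZZ25}\small

\bibitem[AMS12]{AMS12} N.~Alon, A.~Moitra, and B.~Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. In \emph{STOC}, 2012.

\bibitem[CT06]{CT06} T.~Cover and J.~Thomas. \emph{Elements of Information Theory}. Wiley, second edition, 2006.

\bibitem[CTV26]{CTV26} V.~Chandar, A.~Tchamkerten, and S.~Vatedka. Compression of sources with memory and private random access. arXiv:2611.11501, 2026.

\bibitem[DMRK16]{DMRK16} E.~Dupraz, T.~Maugey, A.~Roumy, and M.~Kieffer. Transmission and storage rates for sequential massive random access. arXiv:1612.07163, 2016.

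\bibitem[DPT10]{DPT10} Y.~Dodis, M.~P\u{a}tra\c{s}cu, and M.~Thorup. Changing base without losing space. In \emph{STOC}, 2010.

\bibitem[GM07]{GM07} A.~G\'al and P.~B. Miltersen. The cell probe complexity of succinct data structures. \emph{Theoretical Computer Science}, 2007.

\bibitem[GW74]{GW74} R.~M. Gray and A.~D. Wyner. Source coding for a simple network. \emph{Bell System Technical Journal}, 1974.

\bibitem[HLYZZ25]{HLYZZ25} Y.~Hu, J.~Liang, H.~Yu, J.~Zhang, and R.~Zhou. Optimal static dictionary with worst-case constant query time. In \emph{STOC}, 2025.

\bibitem[KT00]{KT00} J.~Katz and L.~Trevisan. On the efficiency of local decoding procedures for error-correcting codes. In \emph{STOC}, 2000.

\bibitem[LMYA18]{LMYA18} S.~Li, M.~A. Maddah-Ali, Q.~Yu, and A.~S. Avestimehr. A fundamental tradeoff between computation and communication in distributed computing. \emph{IEEE Trans.\ Inf.\ Theory}, 2018.

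\bibitem[MCW15]{MCW15} A.~Mazumdar, V.~Chandar, and G.~Wornell. Local recovery in data compression for general sources. In \emph{ISIT}, 2015.

\bibitem[MHMP15]{MHMP15} A.~Makhdoumi, S.-L. Huang, M.~M\'edard, and Y.~Polyanskiy. On locally decodable source coding. In \emph{ICC}, 2015.

\bibitem[Mil93]{Mil93} P.~B. Miltersen. The bit probe complexity measure revisited. In \emph{STACS}, 1993.

\bibitem[MN14]{MN14} M.~A. Maddah-Ali and U.~Niesen. Fundamental limits of caching. \emph{IEEE Trans.\ Inf.\ Theory}, 2014.

\bibitem[NRR05]{NRR05} J.~Nayak, S.~Ramaswamy, and K.~Rose. Correlated source coding for fusion storage and selective retrieval. In \emph{ISIT}, 2005.

\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J.\ Comput.\ Syst.\ Sci.}, 1994.

\bibitem[Pat08]{Pat08} M.~P\u{a}tra\c{s}cu. Succincter. In \emph{FOCS}, 2008.

\bibitem[PRS97]{PRS97} P.~Pudl\'ak, V.~R\"odl, and J.~Sgall. Boolean circuits, tensor ranks, and communication complexity. \emph{SIAM J.\ Comput.}, 1997.

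\bibitem[RNR10]{RNR10} S.~Ramaswamy, J.~Nayak, and K.~Rose. Fusion coding of correlated sources for storage and selective retrieval. \emph{IEEE Trans.\ Signal Processing}, 58(3), 2010.

\bibitem[RRT23]{RRT23} V.~Ramkumar, N.~Raviv, and I.~Tamo. Access-redundancy tradeoffs in quantized linear computations. arXiv:2305.06101, 2023.

\bibitem[STD17]{STD17} K.~Shanmugam, A.~M. Tulino, and A.~G. Dimakis. Coded caching with linear subpacketization is possible using Ruzsa-Szem\'eredi graphs. In \emph{ISIT}, 2017.

\bibitem[TBW18]{TBW18} K.~Tatwawadi, S.~Saeedi Bidokhti, and T.~Weissman. On universal compression with constant random access. In \emph{ISIT}, 2018.

\bibitem[TR18]{TR18} L.~Tang and A.~Ramamoorthy. Coded caching schemes with reduced subpacketization from linear block codes. \emph{IEEE Trans.\ Inf.\ Theory}, 2018.

\bibitem[VWY20]{VWY20} E.~Viola, O.~Weinstein, and H.~Yu. How to store a random walk. In \emph{SODA}, 2020. arXiv:1907.10874.

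\bibitem[YCTC17]{YCTC17} Q.~Yan, M.~Cheng, X.~Tang, and Q.~Chen. On the placement delivery array design for centralized coded caching scheme. \emph{IEEE Trans.\ Inf.\ Theory}, 2017.

\bibitem[Yu20]{Yu20} H.~Yu. Nearly optimal static Las Vegas succinct dictionary. In \emph{STOC}, 2020.

\end{thebibliography}
\end{document}
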